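\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cornn}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{defns}{Definitions}
\newtheorem{exnum}{Example}

\newcommand{\BC}{\mathbb C}
\newcommand{\BD}{\mathbb D}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\wC}{\widehat{\mathbb C}}
\newcommand{\wDe}{\widehat\Delta}
\newcommand{\CA}{\mathcal A}
\newcommand{\CS}{\mathcal S}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ze}{\zeta}
\newcommand{\Om}{\Omega}
\newcommand{\sm}{\setminus}
\renewcommand{\phi}{\varphi}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

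\begin{document}

\title{Special Points of Algebraic Curves,\\
Harmonic Polynomials\\ and Quadrature Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the number of points of an algebraic curve in $\BC^2$ at which
$w=\bar z$. If the equation of the curve has degree $n$ in $z$ and degree $m$
in $w$, we show that at most $C(m)\,n$ of these points are isolated.
B\'ezout's theorem gives only a bound that is quadratic in $n$.
In particular, a harmonic polynomial $P+\overline R$ with
$\deg P=n>\deg R=m$ has at most $C(m)\,n$ zeros. This proves, for every $m$,
the linear growth of the valence predicted by Wilmshurst; the case $m=1$ is
due to Khavinson and \'Swi\k{a}tek. Our main tool is a substitute for Fatou's
theorem on critical points, which applies to multivalued maps. We also give a
linear bound for the number of special points of a quadrature domain.
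\end{abstract}

\noindent Primary 30C55; Secondary 14P05, 30F10, 31A05, 37F05

\setcounter{section}{-1}

\section{Introduction}

This paper is devoted to one counting problem, which appears in the following
forms:

(1) Special points of a quadrature domain;

(2) Zeros of a harmonic polynomial;

(3) Points of an algebraic curve in $\BC^2$ that lie on the real plane
$w=\bar z$;

(4) Points $z$ such that $\bar z$ is an eigenvalue of a rational matrix
function $F(z)$.

Our starting point is a question in \cite{Yak}. Having related quadrature
domains to real algebraic curves and to rational matrix functions, Yakubovich
asks there for estimates of the number of points in (1). In each of the four
problems, elimination theory gives a quadratic bound. We will see that the
true bound is linear as soon as one of the two coordinates has bounded valence.

Let $\wDe$ be a compact connected Riemann surface, and let $z,w$ be
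non-constant meromorphic functions on it. The basic example is the
desingularization of an irreducible algebraic curve in $\BC^2$, with its
coordinate functions. We extend to this setting a term from the theory of
quadrature domains.

\begin{defns}
1) A point $\de\in\wDe$ is \textit{special} if $z(\de)$ is finite and
$w(\de)=\overline{z(\de)}$.

2) A special point is \textit{isolated} if some neighborhood of it contains
no other special points.

3) A special point is \textit{attracting} if $|dw|<|dz|$ at this point.
\end{defns}

\medskip
{\bf Harmonic polynomials. }
Let $P,R$ be polynomials of degrees $n>m\ge1$. The zeros of the harmonic
polynomial $P+\overline R$ are the special points of the pair $z=R$, $w=-P$
on the Riemann sphere $\wC$. Denote by $N(n,m)$ the largest possible number of
these zeros. The problem of finding $N(n,m)$ goes back to Sheil-Small,
see \cite{ShS}.

\begin{thmA}[Wilmshurst \cite{Wil}]
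The polynomial $P+\overline R$ has at most $n^2$ zeros.
This bound is attained if $m=n-1$.
\end{thmA}

Wilmshurst conjectured that $N(n,m)\le 3n-2+m(m-1)$, so that for a fixed $m$,
the growth in $n$ should be linear. The first case was settled by means of
complex dynamics.

\begin{thmB}[Khavinson and \'Swi\k{a}tek \cite{KS}]
$N(n,1)\le 3n-2$.
\end{thmB}

This bound is sharp \cite{Gey}, and Khavinson and Neumann \cite{KN} obtained
its analogue for rational $P$. For larger $m$, the exact formula proposed by
Wilmshurst is false. Counterexamples were found by Lee, Lerario and Lundberg
\cite{LLL}, who suggested the bound $2m(n-1)+n$ instead. Later, Lundberg
\cite{Lun} proved that $N(n,m)\ge n\sqrt m$. These examples leave open the main
assertion of the conjecture, the linear growth. As far as we know, no bound of
order less than $n^2$ has been proved for any fixed $m\ge2$.

\begin{thm}\label{T1}
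For every $m\ge1$ there is a constant $C(m)$ such that
$$
N(n,m)\le C(m)\,n\qquad\text{for all } n>m.
$$
\end{thm}

\medskip
{\bf Algebraic curves. }
Theorem \ref{T1} is a particular case of our main result.

\begin{thm}\label{T2}
For every $m\ge1$ there is a constant $C(m)$ with the following property.
If $\wDe$ has genus $g$, $\deg z=m$ and $\deg w=n$, then $\wDe$ has at most
$C(m)(n+g)$ isolated special points.
\end{thm}

\begin{cornn}
For every $m\ge1$ there is a constant $C'(m)$ such that the following holds
for all $n\ge1$.

{\bf (1)} If $Q(z,w)$ is a polynomial of degree at most $n$ in $z$ and at most
$m$ in $w$, then the function $Q(z,\bar z)$ has at most $C'(m)\,n$ isolated
zeros.

{\bf (2)} Let $F(z)=A+B_1(z-\Lambda)^{-1}B_2$ be a rational $m\times m$ matrix
function, where $\Lambda$ is an $n\times n$ matrix. Then the set of points $z$
outside the spectrum of $\Lambda$ such that $\bar z$ is an eigenvalue of
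$F(z)$ has at most $C'(m)\,n$ isolated points.
\end{cornn}

The order of growth in $n$ cannot be improved, and the constants must depend
on $m$ (see \S6). We obtain them by a normal family argument, so they are not
explicit. In particular, we do not prove the bound suggested in \cite{LLL}.

Let us explain what makes the case $m\ge2$ different. Special points correspond
to fixed points of the map $\bar w\circ z^{-1}$. If $m=1$, this map is
single-valued. By Fatou's theorem, each attracting fixed point attracts a
critical point, and different fixed points attract different critical points.
This is the argument of \cite{KS} and \cite{KN}. If $m\ge2$, a critical point
may have $m^k$ orbits of length $k$, and they may tend to many different fixed
points. We show that only a bounded number of them matter. Namely, we consider
the orbits that lie in the image of a linearizing map. With few exceptions,
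after a bounded number of steps such an orbit moves so slowly that its past
determines all further choices of the branch.

\medskip
{\bf Quadrature domains. }
A bounded domain $\Om\subset\BC$ is a \textit{quadrature domain} if, for all
integrable analytic functions on $\Om$, the area integral is given by a fixed
finite linear combination of values of the function and of its derivatives.
We will use the description of these domains from \cite{AS}, \cite{Gu83}; see
also \cite{Yak}.

There is a compact Riemann surface $\wDe$ with an anti-analytic involution
$\de\mapsto\de^*$, whose fixed points divide $\wDe$ into two halves
$\wDe_\pm$. There is also a meromorphic function $z$ on $\wDe$, injective and
bounded on $\wDe_+$, such that $\Om$ coincides with $z(\wDe_+)$ up to a finite
set. We always assume that $\Om=z(\wDe_+)$. Put
$w(\de)=\overline{z(\de^*)}$. Then $S=w\circ(z|\wDe_+)^{-1}$ is the
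\textit{Schwarz function} of $\Om$. The degree $n$ of $w$ equals the number of
poles of $S$ and is called the \textit{order} of $\Om$. The genus $p$ of
$\wDe$ equals the number of holes of $\Om$. The special points of $\Om$ are
the points $\ze\in\Om$ where $S(\ze)=\bar\ze$.

\begin{thmC}[Gustafsson \cite{Gu88}]
A quadrature domain of order $n$ has at most $(n-1)^2$ special points.
\end{thmC}

Here $z$ has degree $n$ on $\wDe$, but valence one on $\wDe_+$. This is enough
for a linear bound, which answers the question from \cite{Yak} up to a
constant factor.

\begin{thm}\label{T3}
A quadrature domain of order $n$ with $p$ holes has at most $5(n+p-1)$ special
points. If its boundary has no cusps, it has at least $n+p-1$ special points.
\end{thm}

Lee and Makarov \cite{LM} proved that $p+1\le2n-4$ if $n\ge3$. Hence in this
case there are at most $15n-30$ special points. Lower bounds of the above kind
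go back to Sakai's index theorem \cite{Sak}. Unlike Theorem~\ref{T2}, the upper
bound in Theorem~\ref{T3} needs no new dynamical idea. We obtain it by the
method of \cite{KS}, which was brought into the theory of quadrature domains
in \cite{LM}.

The paper is arranged as follows. In \S1 we formulate Theorem~\ref{T4}, which
counts attracting special points, and construct their linearizing maps.
In \S2 we introduce slow points and annular points and state the lemmas about
them. The crucial one is Lemma~\ref{Lmain}. Theorems \ref{T1}, \ref{T2} and
\ref{T4} are derived from these lemmas in \S3, and the remaining lemmas are
proved in \S4. Theorem~\ref{T3} is proved in \S5. We give two examples in \S6
and mention some open questions in \S7.

\section{Attracting special points and their linearizing maps}

Throughout \S\S1--4, $\wDe$ has genus $g$, $\deg z=m$ and $\deg w=n$.

\begin{thm}\label{T4}
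The number of attracting special points does not exceed $C_0(m)(n+g)$, where
$C_0(m)$ depends only on $m$.
\end{thm}

We regard $\bar w$ as an anti-analytic map of $\wDe$ onto $\wC$. Fix a finite
set $E\subset\wC$ that contains

- the point $\infty$ and at least two finite points;

- all critical values of $z$ and of $\bar w$;

- the values of $z$ at all poles of $w$.

\noindent Then both $z$ and $\bar w$ are unbranched coverings over $\wC\sm E$.
By the Riemann--Hurwitz formula, $E$ can be chosen so that
\begin{equation}\label{cardE}
|E|\le(2m+2g-2)+(2n+2g-2)+n+3\le(2m+4)(n+g).
\end{equation}
We denote by $\CS$ the set of attracting special points $\de_*$ such that
$z(\de_*)\notin E$. For $\de_*\in\CS$, put
$$
\la=\Big|\frac{dw}{dz}(\de_*)\Big|,\qquad
\tau=2\log\frac1\la,\qquad \si(t)=\la\bar t .
$$
Since $\bar w(\de_*)=z(\de_*)\notin E$, we have $0<\la<1$. Notice that
$\si^2(t)=e^{-\tau}t$.

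The next lemma is a version of Fatou's classical continuation of the K\oe nigs
map, see \cite{Mil}, \S8.

\begin{lem}\label{Llin}
For each $\de_*\in\CS$, there is an analytic map
$\psi:\{|t|<1/\la\}\to\wDe$ such that $\psi(0)=\de_*$ and the function
$\phi=z\circ\psi$ has the following properties:

{\bf (1)} $\bar w(\psi(t))=\phi(\si(t))$ for $|t|<1/\la$;

{\bf (2)} $\phi$ takes no values from $E$ in the unit disc $\BD$, but
$\phi(t_*)\in E$ for some $t_*$ with $|t_*|=1$;

{\bf (3)} $\phi'$ has no zeros in $\BD$.
\end{lem}

\begin{proof}
Put $a=z(\de_*)$. Let $G=\bar w\circ z^{-1}$ be the anti-analytic germ at $a$
that corresponds to the branch $z^{-1}(a)=\de_*$. The analytic germ $G\circ G$
fixes $a$ and has multiplier $\la^2$. By K\oe nigs' theorem, it takes the form
$t\mapsto\la^2t$ in some local coordinate. In this coordinate, $G$ commutes
with $t\mapsto\la^2t$, and hence has the form $t\mapsto\mu\bar t$ with
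$|\mu|=\la$. After a rotation, $\mu=\la$. So there is an analytic germ $\phi$
with $\phi(0)=a$, $\phi'(0)\ne0$ and $G\circ\phi=\phi\circ\si$.

Consider the largest disc centered at $0$ to which $\phi$ continues as an
analytic function with values in $\wC\sm E$. By Picard's theorem, its radius
is finite. After a dilation, we can assume that this disc is $\BD$.

The map $\phi\circ\si$ sends the disc $|t|<1/\la$ into $\wC\sm E$. Therefore it
lifts through the covering $\bar w$ to an analytic map $\psi$ with
$\psi(0)=\de_*$. Near the origin, $z\circ\psi=\phi$. Thus $z\circ\psi$ is a
meromorphic continuation of $\phi$ to the disc $|t|<1/\la$, and (1) holds.
Assertion (2) follows from the maximality of $\BD$.

Suppose that $\phi'(t)=0$ for some $t\in\BD$. Since $z$ is unbranched at
$\psi(t)$, the derivative of $\psi$ vanishes at $t$. By (1),
$\phi'(\si(t))=0$. Repeating this, we get $\phi'(\si^k(t))=0$ for all $k$,
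which contradicts $\phi'(0)\ne0$.
\end{proof}

We fix such a map $\psi$ for each $\de_*\in\CS$. If $|t|\le1$, we call the
sequence $\de_j=\psi(\si^j(t))$, $j\ge0$, the \textit{orbit} of the pair
$(\de_*,t)$. It satisfies
\begin{equation}\label{orbit}
z(\de_0)=\phi(t),\qquad z(\de_{j+1})=\bar w(\de_j),\qquad
\lim_{j\to\infty}\de_j=\de_* .
\end{equation}
The orbit determines the pair. Indeed, it determines $\de_*$, and hence $\psi$
and $\si$. Since $\psi$ is injective near the origin, it also determines
$\si^j(t)$ for large $j$, and hence $t$.

\section{Slow points and annular points}

Put $d(\ze)=\dist(\ze,E\sm\{\infty\})$. For $\de_*\in\CS$, consider the
continuous function
$$
v(t)=\frac{\tau\,|t\phi'(t)|}{d(\phi(t))},\qquad t\in\BD .
$$
It measures the speed of the path $s\mapsto\phi(te^{-\tau s})$ relative to
the distance to $E$. One unit of the time $s$ corresponds to two steps of the
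orbit.

\begin{defn}
A point $t\in\BD$ is \textit{slow} (for $\de_*$) if $v(t')\le1/2$ whenever
$|t'|\le|t|$.
\end{defn}

For $m=1$, the basins of different fixed points are disjoint. The following
lemma replaces this fact.

\begin{lem}\label{Lcount}
Let $\ze\in\wC$ and $k\ge0$. There are at most $m^{k+2}$ pairs $(\de_*,t)$,
with $\de_*\in\CS$ and $|t|\le1$, such that $\phi(t)=\ze$ and the point
$\si^k(t)$ is slow.
\end{lem}

\begin{proof}
Let $(\de_j)$ be the orbit of such a pair. By (\ref{orbit}), there are at most
$m^{k+2}$ possibilities for $(\de_0,\dots,\de_{k+1})$. Since the orbit
determines the pair, it suffices to show that for $j\ge k$, the point
$\de_{j+2}$ is obtained from $\de_j$ and $\de_{j+1}$ by a rule that does not
depend on the pair.

The point $t_j=\si^j(t)$ is slow. The path $\alpha(s)=\phi(t_je^{-\tau s})$,
$0\le s\le1$, goes from $z(\de_j)$ to $z(\de_{j+2})=\bar w(\de_{j+1})$. Put
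$d_0=d(z(\de_j))$. Then
$$
|\alpha'(s)|\le\tfrac12\,d(\alpha(s))
\le\tfrac12\big(d_0+|\alpha(s)-\alpha(0)|\big).
$$
By Gronwall's inequality, $|\alpha(s)-\alpha(0)|\le(e^{1/2}-1)d_0<d_0$. So the
path stays in the open disc with center $z(\de_j)$ and radius $d_0$. This disc
does not meet $E$, and there is a unique branch of $z^{-1}$ on it that sends
$z(\de_j)$ to $\de_j$. The path $\psi(t_je^{-\tau s})$ is the lift of $\alpha$
that starts at $\de_j$. Hence $\de_{j+2}$ is the value of this branch at the
point $\bar w(\de_{j+1})$. This is the required rule.
\end{proof}

We would like to assert that every orbit becomes slow after a bounded number
of steps. This is not quite true, see Example 2 in \S6. The exceptions occur
in wide annuli that are free of points of $E$, and we describe them now. Fix
an arbitrary linear order on $E$.

\begin{defn}
A point $\de_*\in\CS$ is \textit{annular} if there is a finite point $b\in E$
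such that the following conditions hold with $\rho=|z(\de_*)-b|$.

a) The annulus $A=\{\rho/10\le|\ze-b|\le10\rho\}$ does not meet $E$, and $b$ is
the first point of the set $\{\ze\in E:|\ze-b|<\rho\}$. We call this set the
\textit{cluster} of $\de_*$.

b) On the component $\CA$ of $z^{-1}(A)$ that contains $\de_*$,
$$
\begin{aligned}
|\bar w-b|&>|z-b|\quad\text{where }\ |z-b|=\rho/2,\\
|\bar w-b|&<|z-b|\quad\text{where }\ |z-b|=2\rho .
\end{aligned}
$$

c) $\CA$ contains at most $2m$ special points.
\end{defn}

If several points $b$ are suitable, we fix one of them. We postpone the proofs
of the three lemmas below until \S4.

\begin{lem}\label{Lann}
There are at most $4m^2|E|$ annular points.
\end{lem}

\begin{lem}\label{Lmain}
There is an integer $K\ge1$, depending only on $m$, such that if $\de_*\in\CS$
is not annular, then all points $t$ with $|t|\le\la^{2K}$ are slow.
\end{lem}

The last lemma permits us to deal with degenerate special points.

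\begin{lem}\label{Lpert}
Let $\de_0$ be an isolated special point, and put $f=w-\bar z$. There is an
open half-plane $H$, with $0\in\partial H$, that has the following property.
For each neighborhood $V$ of $\de_0$ and each compact set $\Sigma\subset H$,
one has $\varepsilon\Sigma\subset f(V)$ for all sufficiently small
$\varepsilon>0$.
\end{lem}

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T4}}

In this section we take Lemmas \ref{Lann}--\ref{Lpert} for granted.

\begin{proof}[Proof of Theorem \ref{T4}]
At most $m|E|$ attracting special points lie outside $\CS$. Suppose that
$\de_*\in\CS$ is not annular, and let $t_*$ be as in Lemma~\ref{Llin}. Then
$\phi(t_*)\in E$, and the point $\si^{2K}(t_*)$ is slow by Lemma~\ref{Lmain}.
Applying Lemma~\ref{Lcount} to each $\ze\in E$, we see that there are at most
$m^{2K+2}|E|$ such points $\de_*$. By Lemma~\ref{Lann}, the total number of
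attracting special points does not exceed
$$
\big(m+4m^2+m^{2K+2}\big)|E| .
$$
It remains to use (\ref{cardE}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
As in \cite{KS}, we combine a perturbation with the argument principle.

The special points are the zeros of a non-zero real-analytic function, so they
form a set of zero area. Choose $\ze_0\in\BC$ that is not a value of $z$ on
this set, and replace $z,w$ by $(z-\ze_0)^{-1}$, $(w-\bar\ze_0)^{-1}$. The
degrees do not change, and isolated special points remain isolated special
points. Now $z$ and $w$ have no common poles. Hence $f=w-\bar z$ is a
continuous map of $\wDe$ to $\wC$. By counting the preimages of $\infty$, one
sees that its degree is $n-m$.

Take any $N$ isolated special points, and let $H_1,\dots,H_N$ be the
half-planes given by Lemma~\ref{Lpert}. Choose a point $c_0$ that lies on none
of the lines $\partial H_j$. Replacing $c_0$ by $-c_0$ if necessary, we can
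assume that $c_0$ belongs to $H_j$ for at least $N/2$ indices $j$. So does a
small closed disc $\Sigma$ centered at $c_0$. Apply Lemma~\ref{Lpert} to
disjoint neighborhoods of our points. We get that for a small $\varepsilon$,
every $c\in\varepsilon\Sigma$ has at least $N/2$ preimages under $f$. By
Sard's theorem, we can take $c$ to be a regular value.

Let $N_+$ and $N_-$ be the numbers of preimages of $c$ at which the Jacobian
$|w'|^2-|z'|^2$ of $f$ is positive and negative, respectively. Then
$N_+-N_-=n-m$. The points counted by $N_-$ are attracting special points of
the pair $z$, $w-c$. By Theorem~\ref{T4},
$$
N/2\le N_++N_-=2N_-+n-m\le2C_0(m)(n+g)+n .
$$
So one can put $C(m)=4C_0(m)+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Theorem A, all zeros of $P+\overline R$ are isolated. Apply
Theorem~\ref{T2} to $\wDe=\wC$, $z=R$, $w=-P$.
\end{proof}

\begin{proof}[Proof of the Corollary]
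We can assume that $Q\not\equiv0$ and that $C(m)$ increases with $m$. The
irreducible factors of $Q$ that depend on only one variable give at most $n+m$
zeros. Let $Q_j$ be any other irreducible factor, of degrees $n_j$ in $z$ and
$m_j$ in $w$. On the desingularization $\wDe_j$ of the curve $Q_j=0$, we have
$\deg z=m_j$ and $\deg w=n_j$. The genus $g_j$ of $\wDe_j$ is at most
$(n_j-1)(m_j-1)$, so that $n_j+g_j\le mn_j$.

If an isolated zero of $Q(z,\bar z)$ is a zero of $Q_j(z,\bar z)$, then it is
the $z$-coordinate of an isolated special point of $\wDe_j$. Since
$\sum n_j\le n$, assertion (1) holds with $C'(m)=mC(m)+m+1$. To get (2), apply
(1) to the polynomial
$$
\det(z-\Lambda)\det\big(w-F(z)\big)=
\det\begin{pmatrix}z-\Lambda&B_2\\ B_1&w-A\end{pmatrix}.\qedhere
$$
\end{proof}

\section{Proofs of the auxiliary lemmas}

\begin{proof}[Proof of Lemma \ref{Lann}]
Any two clusters are either disjoint or nested. Indeed, suppose that clusters
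$X$ and $X'$ intersect and correspond to $(b,\rho)$ and $(b',\rho')$, where
$\rho\le\rho'$. By a), the diameter of $X$ is less than $\rho/5$, and $X'$ lies
within the distance $\rho'/10$ from $b'$. Hence $X$ lies within the distance
$\rho'$ from $b'$, that is, $X\subset X'$. It follows that there are at most
$2|E|$ different clusters.

Fix a cluster $X$. It determines the point $b$. Let $A_X$ be the largest open
annulus centered at $b$ that separates $X$ from $E\sm X$; its radii may be $0$
or $\infty$. It contains the annuli $A$ of all annular points with cluster
$X$. The set $z^{-1}(A_X)$ has at most $m$ components, and each of them is a
cyclic covering of $A_X$. So it suffices to prove that each component $W$
contains at most $2m$ annular points with cluster $X$.

Take two such points in $W$, and let $\rho\le\rho'$ be their radii. Notice that
their sets $\CA$ are the whole parts of $W$ that lie over the corresponding
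annuli. We claim that $\rho'\le4\rho$. The function
$$
h=\frac{w-\bar b}{z-b}
$$
is analytic on $W$, because $E$ contains the values of $z$ at the poles of
$w$. By b), $|h|<1$ on the two curves $|z-b|=2\rho$ and $|z-b|=2\rho'$ in $W$,
whereas $|h|>1$ on the curve $|z-b|=\rho'/2$. If $\rho'>4\rho$, the third curve
lies between the first two, which contradicts the maximum principle.

Thus all annular points in $W$ with cluster $X$ lie in the set $\CA$ of any one
of them. By c), there are at most $2m$ of them.
\end{proof}

Before proving Lemma \ref{Lmain}, we note a consequence of Bloch's theorem.
Suppose that $L$ is analytic in the disc $|t|<r$ and that $e^L$ takes each
value at most $M$ times there. Then
\begin{equation}\label{bloch}
(r-|t|)\,|L'(t)|\le\beta M,\qquad |t|<r,
\end{equation}
where $\beta$ is an absolute constant. Indeed, the image of $L$ contains a disc
whose radius is at least an absolute constant times $(r-|t|)|L'(t)|$. An open
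disc of radius greater than $\pi M$ contains $M+1$ points that are congruent
modulo $2\pi i$.

The proof below is a rescaling argument in the spirit of Zalcman \cite{Zal}.
Its main point is that Lemma~\ref{Lcount} makes the derivative of the limit
function a function of exponential type, while Lemma~\ref{Llin} makes it
zero-free.

\begin{proof}[Proof of Lemma \ref{Lmain}]
Suppose that the assertion fails for some $m$. Then for each $\nu=1,2,\dots$,
there are $\wDe$, $z$, $w$, $E$ with $\deg z=m$ and a non-annular point
$\de_*\in\CS$, for which some point of modulus at most
$\la^{2\nu}=e^{-\nu\tau}$ is not slow. All these objects depend on $\nu$, but
we will often omit this index. We will pass to subsequences without changing
the notation. Our goal is to show that $\de_*$ is annular for large $\nu$.

Since $v$ is continuous and $v(0)=0$, there is a slow point $t_0$ such that
$$
0<|t_0|\le e^{-\nu\tau},\qquad v(t_0)=1/2 .
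$$
Let $b$ be a finite point of $E$ nearest to $\phi(t_0)$. By Lemma~\ref{Llin},
the function $L=\log(\phi-b)$ has an analytic branch in $\BD$, and $L'$ has no
zeros there. Put
$$
u_\nu(s)=L(t_0e^{\tau s})-L(t_0),\qquad \Ree s<\nu .
$$
Then $u_\nu(0)=0$, $|u_\nu'(0)|=v(t_0)=1/2$, and $u_\nu'$ has no zeros.

\smallskip
{\bf a)} \textit{Estimates of $u_\nu'$.}
Let $k$ be an integer, $0\le k\le\nu$. If $|t|<|t_0|e^{k\tau}$, then the point
$\si^{2k}(t)$ is slow. By Lemma~\ref{Lcount},
\begin{equation}\label{val}
\phi\ \text{ takes each value at most $m^{2k+2}$ times in the disc }\
|t|<|t_0|e^{k\tau}.
\end{equation}
Let $\Ree s\le k-1$, and put $t=t_0e^{\tau s}$, $r=|t_0|e^{k\tau}$. Then
$r-|t|\ge(e^\tau-1)|t|$. Since $u_\nu'(s)=\tau tL'(t)$, we obtain from
(\ref{bloch}) that
\begin{equation}\label{der}
|u_\nu'(s)|\le\beta m^{2k+2}\frac{\tau}{e^\tau-1}\le\beta m^{2k+2},
\qquad \Ree s\le k-1 .
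\end{equation}
Putting $s=0$ and $k=1$, we see that the numbers $\tau=\tau_\nu$ are bounded
from above. So we can assume that $\tau_\nu\to\tau_\infty\in[0,\infty)$.

\smallskip
{\bf b)} \textit{The limit function.}
By (\ref{der}), we can assume that $u_\nu$ converge locally uniformly to an
entire function $u$. It satisfies $|u'(0)|=1/2$ and
$$
|u'(s)|\le\beta m^6\,m^{2\max(\Ree s,\,0)},\qquad s\in\BC .
$$
By Hurwitz's theorem, $u'$ has no zeros. Therefore, by Hadamard's factorization
theorem,
\begin{equation}\label{expo}
u'(s)=u'(0)e^{\kappa s}.
\end{equation}
Since $u'$ is bounded in the left half-plane, $\kappa$ is real and
$\kappa\ge0$.

\smallskip
{\bf c)} \textit{The number $\tau_\infty$ is positive.}
By (\ref{expo}), the non-constant function $e^u$ has a period $\omega\ne0$. One
can take $\omega=2\pi i/u'(0)$ if $\kappa=0$, and $\omega=2\pi i/\kappa$ if
$\kappa>0$. Choose $s_0$ so that all points $s_0+j\omega$, $0\le j\le m^2$, lie
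in the open left half-plane. By Hurwitz's theorem, for large $\nu$ the function
$e^{u_\nu}$ takes the value $e^{u(s_0)}$ at some points
$s_{j,\nu}\to s_0+j\omega$. So $\phi$ takes one and the same value at all points
$t_0\exp(\tau_\nu s_{j,\nu})$, and these points lie in the disc $|t|<|t_0|$.
If $\tau_\nu\to0$, these $m^2+1$ points are distinct for large $\nu$. This
contradicts (\ref{val}) with $k=0$.

Hence $\tau_\infty>0$, and $\la_\nu\to\la_\infty=e^{-\tau_\infty/2}\in(0,1)$.

\smallskip
{\bf d)} \textit{The function $\phi$ is close to an exponential.}
The functions $U_\nu(t)=L(t_0t)-L(0)$ are analytic in the discs
$|t|<e^{\nu\tau_\nu}$, whose radii tend to infinity. We have $U_\nu(0)=0$ and
$$
\tau_\nu e^{\tau_\nu s}\,U_\nu'(e^{\tau_\nu s})=u_\nu'(s).
$$
By (\ref{der}) and the maximum principle, the functions $U_\nu'$ are locally
uniformly bounded. So we can assume that $U_\nu$ converge to an entire function
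$U$. By (\ref{expo}),
$$
|U'(t)|=\frac1{2\tau_\infty}\,|t|^{\kappa/\tau_\infty-1},\qquad t\ne0 .
$$
The functions $U_\nu'$ have no zeros, and Hurwitz's theorem gives $U'(0)\ne0$.
Hence $\kappa=\tau_\infty$ and $U(t)=ct$, where $c\ne0$.

Put $a=\phi(0)=z(\de_*)$, $\rho=|a-b|$ and $c_\nu=t_0/c$. We have proved that
\begin{equation}\label{limit}
\phi(c_\nu\xi)=b+(a-b)\,e^{\ell_\nu(\xi)},\qquad \ell_\nu(0)=0,
\end{equation}
where $\ell_\nu$ are analytic and $\ell_\nu(\xi)\to\xi$ locally uniformly in
$\BC$. For $\xi$ in any fixed compact set and large $\nu$, the point
$c_\nu\xi$ lies in $\BD$.

\smallskip
{\bf e)} \textit{The point $\de_*$ is annular.}
Recall that $\phi$ omits $E$ in $\BD$. By (\ref{limit}), for any fixed $T>1$
and large $\nu$, the annulus $\rho/T\le|\ze-b|\le T\rho$ does not meet $E$. In
particular, the set $\{\ze\in E:|\ze-b|<\rho\}$ has diameter $o(\rho)$. Replace
$b$ by the first point of this set, and change $\rho$ and $\ell_\nu$
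accordingly. For large $\nu$ this does not change the set, and (\ref{limit})
remains true. Now condition a) of the definition holds.

The component $\CA$ is a covering of $A$ of some degree $q\le m$. We can assume
that $q$ does not depend on $\nu$ and that $\bar c_\nu/c_\nu\to\eta$, where
$|\eta|=1$. On any fixed disc, the inverse functions $\ell_\nu^{-1}$ are
defined for large $\nu$ and tend to the identity. Put
$$
\chi(\xi)=\psi\big(c_\nu\ell_\nu^{-1}(\xi)\big),\qquad
\Gamma_\nu(\xi)=\ell_\nu\Big(\la_\nu\frac{\bar c_\nu}{c_\nu}\,
\overline{\ell_\nu^{-1}(\xi)}\Big).
$$
By (\ref{limit}) and assertion (1) of Lemma~\ref{Llin},
\begin{equation}\label{chi}
z(\chi(\xi))=b+(a-b)e^{\xi},\qquad
\bar w(\chi(\xi))=b+(a-b)e^{\Gamma_\nu(\xi)} .
\end{equation}
The functions $\Gamma_\nu$ are anti-analytic, and
$\Gamma_\nu(\xi)\to\la_\infty\eta\bar\xi$ locally uniformly.

Since $\chi(0)=\de_*$, the first formula in (\ref{chi}) shows that $\chi$ maps
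the rectangle
$$
\Pi=\{|\Ree\xi|\le\log10,\ \ 0\le\Imm\xi\le2\pi q\}
$$
onto $\CA$, and that $\chi(2\pi iq)=\de_*$. By the second formula,
$\Gamma_\nu(2\pi iq)\in2\pi i\BZ$. Passing to the limit, we get that
$q\la_\infty\eta$ is an integer, so that $\eta=\pm1$. Consequently,
$$
\log\frac{|\bar w-b|}{|z-b|}\,(\chi(\xi))
=\Ree\Gamma_\nu(\xi)-\Ree\xi=(\la_\infty\eta-1)\Ree\xi+o(1)
$$
uniformly on $\Pi$. Since $\la_\infty\eta<1$, condition b) holds for large
$\nu$.

Finally, by (\ref{chi}), the point $\chi(\xi)$ is special if and only if
$\Gamma_\nu(\xi)-\xi\in2\pi i\BZ$. For large $\nu$, the map $\Gamma_\nu$ has
Lipschitz constant less than $1$ on the convex set $\Pi$. Hence
$\xi\mapsto\Gamma_\nu(\xi)-\xi$ is injective on $\Pi$. Its imaginary part equals
$-(1+\la_\infty\eta)\Imm\xi+o(1)$ and therefore lies in the interval
$(-4\pi q,2\pi)$. This interval contains $2q$ multiples of $2\pi$. So $\CA$
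contains at most $2q\le2m$ special points, which is condition c).

Thus $\de_*$ is annular for large $\nu$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lpert}]
In a local coordinate $\ze$ centered at $\de_0$, the function $f$ is harmonic,
and
$$
f=\alpha_1\ze^k+\overline{\alpha_2\ze^k}+O(|\ze|^{k+1}),
\qquad (\alpha_1,\alpha_2)\ne(0,0).
$$
If $|\alpha_1|\ne|\alpha_2|$, then $f$ has local degree $\pm k$. In this case
$f(V)$ is a neighborhood of $0$, and any half-plane will do.

Let $|\alpha_1|=|\alpha_2|$. Multiplying $f$ by a unimodular constant, we can
assume that its leading term is real. Then $\Ree f$ is the real part of an
analytic function with a zero of order $k$. After a change of the local
coordinate, $\Ree f=\Ree\ze^k$ and $\Imm f=O(|\ze|^{k+1})$. Substitute a
continuous branch $\ze=\xi^{1/k}$, defined for $\Imm\xi\ge0$. We get
$$
f=\Ree\xi+ih(\xi),
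$$
where $h$ is real and continuous, and $h(\xi)=o(|\xi|)$.

Since $\de_0$ is an isolated zero of $f$, the function $h(iy)$ has a constant
sign for small $y>0$. Changing the sign of the imaginary axis in the image if
necessary, we can assume that $h(iy)>0$. Let $H$ be the upper half-plane. Given
$V$, fix $y_0>0$ so small that $h(iy_0)>0$ and the rectangle
$|\Ree\xi|\le y_0$, $0\le\Imm\xi\le y_0$ corresponds to a subset of $V$. If
$\varepsilon$ is small and $c_1+ic_2\in\varepsilon\Sigma$, then
$$
h(c_1)<c_2<h(c_1+iy_0).
$$
Hence $f$ takes the value $c_1+ic_2$ on the segment $[c_1,c_1+iy_0]$.
\end{proof}

\section{Special points of a quadrature domain. Proof of Theorem \ref{T3}}

We return to the notation for quadrature domains from the Introduction. By
Theorem C, the number of special points of $\Om$ is finite. A special point $a$
will be called \textit{repelling} if $|S'(a)|>1$.

The cusps of $\partial\Om$ correspond to the critical points of $z$ on
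$\partial\wDe_+$. These critical points are simple, because $z$ is injective on
$\wDe_+$. Let $c$ be their number. By symmetry, $w$ has the same critical
points on $\partial\wDe_+$ and has no critical points in $\wDe_-$. By the
Riemann--Hurwitz formula, the map $S:\Om\to\wC$ has
\begin{equation}\label{crit}
2n+2p-2-c
\end{equation}
critical points, counted with multiplicities.

\begin{lem}\label{Lfatou}
At most $2n+2p-2$ special points of $\Om$ are not repelling.
\end{lem}

\begin{proof}
The anti-analytic map $G=\overline S$ extends continuously to $\partial\Om$ and
fixes each point of $\partial\Om$. Hence $G:G^{-1}(\Om)\to\Om$ is proper. By
(\ref{crit}), it suffices to show that each non-repelling special point $a$ is
the limit of the $G$-orbit of a critical point of $S$. This is clear if
$S'(a)=0$.

If $0<|S'(a)|<1$, there is a small disc $V\ni a$ and a conformal map $\phi$ of
a disc onto $V$ such that $G^2(\phi(t))=\phi(|S'(a)|^2t)$.

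If $|S'(a)|=1$, then $G^2$ is tangent to the identity at $a$. It is not the
identity, since otherwise $G$ would be a local anti-analytic involution and
would have an arc of fixed points. Hence there is an attracting petal $V$ and a
conformal map $\phi$ of a right half-plane onto $V$ such that
$G^2(\phi(t))=\phi(t+1)$, see \cite{Mil}, \S10.

In both cases, the $G$-orbits of all points of the open set
$B=\bigcup_{k\ge0}G^{-k}(V)$ tend to $a$. Suppose that $B$ contains no critical
points. Then $G^2:G^{-2}(B)\to B$ is an unbranched covering, and
$G^{-2}(B)\subset B$. By successive lifting, the functional equation continues
$\phi$ to an entire function with values in $\Om$. This contradicts Liouville's
theorem.
\end{proof}

\begin{lem}\label{Lindex}
The sum of the indices of the zeros of $f(\ze)=S(\ze)-\bar\ze$ in $\Om$ is at
most $n+p-1$. It equals $n+p-1$ if $c=0$.
\end{lem}

\begin{proof}
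Near each boundary curve of $\wDe_+$, choose a coordinate $\xi=x+iy$,
$x\in\BR/2\pi\BZ$, in which $\wDe_+$ is given by $y>0$ and the involution is
$\xi\mapsto\bar\xi$. Fix a small $y>0$. The function $f$ has $n$ poles. So the
sum of the indices equals $n+W$, where $W$ is the total winding number of $f$
along the curves $\Imm\xi=y$. In our coordinate,
$$
f=w(x+iy)-w(x-iy)=2iy\,F_y(x),\qquad
F_y(x)=\frac12\int_{-1}^1w'(x+i\theta y)\,d\theta .
$$

Let $W_0$ be the total winding number of $w'(x+iy)$ along the same curves. By
the argument principle for differentials, $W_0$ equals the number of zeros of
$dw$ in $\wDe_+$, minus the number of its poles, plus the Euler characteristic
of $\wDe_+$. By (\ref{crit}),
$$
W_0=(2n+2p-2-c)-2n+(1-p)=p-1-c .
$$

Away from the cusps, both $F_y(x)$ and $w'(x+iy)$ are close to $w'(x)\ne0$.
Consider a short interval around a cusp $x_0$. After division by $w''(x_0)$,
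both functions have strictly increasing real parts on this interval. Neither of
them vanishes, and they go from nearly the same point of the left half-plane to
nearly the same point of the right half-plane. So the increments of their
arguments differ by at most $2\pi+o(1)$. Therefore $W\le W_0+c=p-1$, with
equality if $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Since $\partial f/\partial\bar\ze=-1$, the differential of $f$ never vanishes.
Near a zero, $f$ therefore takes the form $(x,y)\mapsto(x,h(x,y))$ in suitable
real coordinates. Hence the index of each zero is $-1$, $0$ or $1$. Together
with Lemma~\ref{Lindex}, this gives the lower bound.

Let $N_1$ be the number of repelling special points and $N_2$ the number of the
other ones. Each repelling point has index $1$. By Lemma~\ref{Lindex},
$N_1-N_2\le n+p-1$. By Lemma~\ref{Lfatou},
$$
N_1+N_2\le n+p-1+2N_2\le5(n+p-1).\qedhere
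$$
\end{proof}

\section{Concrete examples}

\begin{exnum}[a curve with $2mn$ special points]
Let $n\ge m$, and put
$$
Q(z,w)=\prod_{k=1}^m(zw-k)+\varepsilon z^n,\qquad\varepsilon>0 .
$$
If $Q(z,\bar z)=0$, then $z\ne0$ and $z^n$ is real. So all zeros lie on $2n$
rays. On each ray, the equation takes the form
$\prod_k(|z|^2-k)\pm\varepsilon|z|^n=0$. It has finitely many solutions, and at
least $m$ of them if $\varepsilon$ is small. Hence the bound in the Corollary
has the right order in $n$, and $C'(m)\ge2m$. Similarly, the result of
\cite{Lun} shows that $C(m)\ge\sqrt m$ in Theorem~\ref{T1}.
\end{exnum}

\begin{exnum}[an annular point]
On the Riemann sphere with coordinate $\ze$, take $z=\ze^2$ and $w=\ze$. The
point $\de_*=1$ is special and attracting, with $\la=1/2$. For any $T>1$, we
can put $E=\{0,T,\infty\}$. Then $\psi(t)=T^{t/2}$ and $\phi(t)=T^t$. Since
$d(\phi)\le|\phi|$, we have $v(t)\ge|t|\log4\,\log T$. So the number of steps
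after which an orbit becomes slow is unbounded as $T\to\infty$. This shows that
annular points have to be excluded from Lemma~\ref{Lmain}. By part d) of its
proof, every exception looks like this one: $\phi$ is close to an exponential.
\end{exnum}

\section{Further perspectives}

We mention three questions that our results leave open.

1) What is the true growth of the constants in $m$? The conjecture of
\cite{LLL} and Example 1 suggest that it is linear. A quantitative form of
Lemma~\ref{Lmain} would give an explicit constant. However, the factor
$m^{2K+2}$ in the proof of Theorem~\ref{T4} shows that a polynomial bound
requires a finer count of the first steps of an orbit.

2) The curves studied in \cite{Yak} are separated real curves on which $z$ is
bounded, but not necessarily injective, on the half $\wDe_+$. They arise from
subnormal operators with finite rank self-commutator. Suppose that $z$ takes
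each value at most $m$ times on $\wDe_+$. Is the number of isolated special
points in $\wDe_+$ at most $C(m)(n+g)$? Theorem~\ref{T3} gives this for $m=1$.
For $m\ge2$, the image of a linearizing map may cross the real part of the
curve and enter $\wDe_-$, where the valence of $z$ is not controlled.

3) We do not expect the constant $5$ in Theorem~\ref{T3} to be sharp for all
$n$ and $p$, because the holes of a quadrature domain also absorb critical
points \cite{LM}. It would be interesting to know exactly which numbers of
special points occur for given $n$ and $p$.

\end{document}
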